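\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}{Proposition}[section]
\theoremstyle{remark}
\newtheorem{remark}{Remark}[section]
\newcommand{\R}{\mathbb R}
\newcommand{\e}{\varepsilon}
\newcommand{\av}[1]{\langle #1\rangle}
\newcommand{\dv}{\operatorname{div}}
\newcommand{\loc}{\mathrm{loc}}
\newcommand{\cE}{\mathcal E}
\newcommand{\tp}{\tilde p}
\newcommand{\tH}{\tilde h}
\newcommand{\tP}{\tilde P}
\newcommand{\tb}{\tilde b}

\title[Zero viscosity-capillarity limit]{The sharp threshold for the zero viscosity-capillarity limit of one-dimensional Korteweg fluids away from vacuum}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We study the one-dimensional Navier--Stokes--Korteweg system with viscosity $\e$ and capillarity $\delta$, for large data and arbitrary far-field states. Convergence to Euler flows with shocks is known when $\delta=O(\e^2)$, and was expected to fail beyond this range. We prove that away from vacuum the correct condition is $\delta=o(\e)$. For $1<\gamma\le2$, it implies strong subsequential convergence to an energy-dissipating Euler solution wherever the density stays bounded below. If instead $\delta/\e$ has a positive limit, compactness fails for every shock wave. Only four conservation laws are available in this regime. The main step shows that they force Young measures of arbitrary size to be Dirac masses, which DiPerna proved for measures of small support.
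\end{abstract}

\maketitle

\section{Introduction}\label{sec:intro}

In the theory of capillary fluids due to van der Waals and Korteweg, and put on a thermodynamic footing by Dunn and Serrin \cite{DS}, the energy depends on the gradient of the density. The resulting Navier--Stokes--Korteweg (NSK) equations are both viscous and dispersive. In one dimension and in Eulerian coordinates they read
\begin{equation}\label{NSK}
\begin{aligned}
&\rho_t+(\rho u)_x=0,\\
&(\rho u)_t+(\rho u^2+p(\rho))_x=\e(\mu(\rho)u_x)_x+\delta\rho\Big(\kappa(\rho)\rho_{xx}+\frac12\kappa'(\rho)\rho_x^2\Big)_x .
\end{aligned}
\end{equation}
Here $\rho$ is the density, $u$ is the velocity, and $p(\rho)=\rho^\gamma/\gamma$ with $\gamma>1$. The functions $\mu$ and $\kappa$ are smooth and positive on $(0,\infty)$, and $\e,\delta\in(0,1]$. We prescribe arbitrary far-field states $(\rho_\pm,u_\pm)$ with $\rho_\pm>0$. For $\e=\delta=1$, and up to the normalization of $p$, this is the system that Han and Kim \cite{HK} study in mass coordinates.

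The formal limit of \eqref{NSK} as $\e,\delta\to0$ is the Euler system
\begin{equation}\label{Euler}
\rho_t+m_x=0,\qquad m_t+(\rho u^2+p)_x=0,\qquad m=\rho u.
\end{equation}
Its shocks are selected by the energy inequality
\begin{equation}\label{EI}
E_t+(mb)_x\le0,
\end{equation}
where
\[
\theta=\gamma-1,\qquad h=\frac{\rho^\theta}{\theta},\qquad P=\rho h-p=\frac{\rho^\gamma}{\gamma\theta},\qquad E=\frac{\rho u^2}2+P,\qquad b=\frac{u^2}2+h .
\]
We ask how large the capillarity may be, relative to the viscosity, if the fluid is to behave like an Euler flow after shocks have formed.

\subsection{Related works}
For fixed coefficients, Han, Kang, Kim and Lee \cite{HKKL} proved the stability of a weak viscous-dispersive shock. Han and Kim \cite{HK} treated its composition with a rarefaction wave, and later the heat-conducting case \cite{HK2}. After hyperbolic rescaling, such large-time results concern the regime $\delta=\e^2$. In the same regime, Eun, Kang and Kim \cite{EKK} proved that weak Riemann shocks are stable in the class of zero viscosity-capillarity limits.

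For general large data, the limit has been justified by compensated compactness. This goes back to DiPerna \cite{D83}, and to Chen and Perepelitsa \cite{CP} for the Navier--Stokes equations. Charve and Haspot \cite{CH} treated \eqref{NSK} with $\mu=\rho$, $\kappa=1/\rho$ and $\delta\sim\e^2$. Germain and LeFloch \cite{GL} covered a broad class of coefficients for $1<\gamma\le5/3$, with vacuum allowed, under the condition $\delta=O(\e^2)$. They describe this condition as necessary, on the ground that oscillations would otherwise prevent strong convergence (see Section 1.3 of the arXiv version). The same picture appears in the survey \cite{LM}.

Traveling waves suggest another threshold. Oscillations of wavelength $\sqrt\delta$ are damped at the rate $\e/\delta$, so the oscillatory tail of a shock has length $\delta/\e$. Indeed, Perthame and Ryzhik \cite{PR} showed that the traveling waves of the KdV--Burgers equation converge to the entropy shock when $\delta/\e\to0$. For the system \eqref{NSK}, we know of no result on the Cauchy problem that allows both shocks and $\delta\gg\e^2$.

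The obstacle is the following. The usual method needs an infinite family of entropies. For a general entropy, the capillarity produces terms such as $\delta\rho_x^2u_x$, which the energy estimates bound in $L^1$ only by $\sqrt\delta/\e$. Four conservation laws escape this problem, because they persist for $\e=0$ and $\delta>0$. They are those of mass, momentum, velocity and energy. DiPerna \cite{D85} proved, in mass coordinates, that these four laws reduce a Young measure to a point provided that its support is small. Lorent and Peng \cite{LP} showed that mass, momentum and energy alone do not suffice for this, even locally. No smallness of the oscillations is known for \eqref{NSK} when $\delta\gg\e^2$, so we need a reduction theorem for measures of arbitrary size.

\subsection{Main Theorems}
Let $\hat\rho,\hat u$ be smooth monotone functions equal to $\rho_\pm,u_\pm$ for $\pm x\ge1$, and put $P(\rho|\hat\rho)=P(\rho)-P(\hat\rho)-h(\hat\rho)(\rho-\hat\rho)$. By a \emph{smooth solution} on $[0,T]$ we mean a solution with $\inf\rho>0$ and $(\rho-\hat\rho,u-\hat u)\in C^1([0,T];H^s(\R))$ for every $s$. For global existence with large data, see \cite{CCDZ,GL}.

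We consider smooth solutions $(\rho_n,u_n)$ with parameters $(\e_n,\delta_n)$, whose initial energies are bounded:
\begin{equation}\label{data}
\sup_n\int_\R\Big(\rho_n(u_n-\hat u)^2+P(\rho_n|\hat\rho)+\Big(\delta_n\kappa(\rho_n)+\e_n^2\frac{\mu(\rho_n)^2}{\rho_n^3}\Big)(\partial_x\rho_n)^2\Big)(0,x)\,dx<\infty .
\end{equation}
Let $\Omega$ be the open set of points of $(0,T)\times\R$ that have a neighborhood on which $\rho_n$ has a positive lower bound independent of $n$. We assume one of the following.
\begin{itemize}
\item[(I)] \emph{Power laws.} We have $1<\gamma\le2$, $\mu=\rho^\alpha$ and $\kappa=\rho^\beta$, with
\[
0\le\alpha\le\gamma,\qquad 2\alpha-4<\beta\le\alpha-2 .
\]
\item[(II)] \emph{Arbitrary $\mu$ and $\kappa$.} We have $\inf_n\delta_n/\e_n^2>0$ and $0<\rho_*\le\rho_n\le\rho^*$ on $[0,T]\times\R$. If $\gamma>2$, we also require $\rho^*\le(1+\eta)\rho_*$, with $\eta=\eta(\gamma)$ from Theorem \ref{thm:rigid}.
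\end{itemize}

\begin{theorem}\label{thm:main}
Assume \eqref{data} and either \textup{(I)} or \textup{(II)}. Suppose that
\begin{equation}\label{regime}
\e_n\to0,\qquad \delta_n/\e_n\to0 .
\end{equation}
Then a subsequence of $(\rho_n,u_n)$ converges to a limit $(\rho,u)$, almost everywhere in $\Omega$ and in $L^2_\loc(\Omega)$. The capillary energy $\delta_n\kappa(\rho_n)(\partial_x\rho_n)^2$ tends to zero in $L^1_\loc(\Omega)$. The limit satisfies \eqref{Euler} and \eqref{EI} in the sense of distributions in $\Omega$, and $u_t+b_x$ is a Radon measure there.

If $\Omega=(0,T)\times\R$, then $(\rho,\rho u)$ solves the Cauchy problem whose datum is the weak limit of $(\rho_n,\rho_nu_n)(0,\cdot)$.
\end{theorem}

Condition \eqref{regime} cannot be weakened, whatever the coefficients and the size of the waves.

\begin{theorem}\label{thm:sharp}
Let $\gamma>1$, $\mu$ and $\kappa$ be arbitrary, and let $(\rho_\pm,u_\pm)$ be connected by a Lax shock. Suppose that $\e_n\to0$ and $\delta_n/\e_n\to\ell\in[0,\infty)$. Then the viscous-dispersive shock waves of \eqref{NSK}, suitably translated, satisfy \eqref{data} and take values in a fixed compact subset of $(0,\infty)\times\R$. If $\ell=0$, they converge to the Lax shock in $L^2_\loc$. If $\ell>0$, no subsequence converges almost everywhere.
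\end{theorem}

To state the reduction theorem, we write the four laws as pairs of a density and a flux:
\begin{equation}\label{fields}
F_1=(\rho,m),\qquad F_2=(m,\rho u^2+p),\qquad F_3=(u,b),\qquad F_4=(E,mb).
\end{equation}
Put $(a_1,a_2)\wedge(c_1,c_2)=a_1c_2-a_2c_1$. For a probability measure $\nu$ in the variables $(\rho,u)$, with average $\av\cdot$, define
\[
[i,j]=\av{F_i\wedge F_j}-\av{F_i}\wedge\av{F_j}.
\]
Tartar's commutation relations are the equations $[i,j]=0$. Integrability is measured by the weight
\[
W=\rho(1+u^4)+\rho^{\gamma+1}.
\]

\begin{theorem}\label{thm:rigid}
Let $\nu$ be a probability measure on $[\rho_*,\infty)\times\R$, with $\rho_*>0$ and $\av W<\infty$.
\begin{enumerate}
\item Let $1<\gamma\le2$. If
\begin{equation}\label{relations}
[3,1]=[3,2]=0,\qquad [3,4]+\av\rho^{\gamma-2}[1,2]\le0,
\end{equation}
then $\nu$ is a Dirac mass.
\item Let $\gamma>2$. There is $\eta=\eta(\gamma)>0$ with the following property. If $\nu$ is supported in $\{\rho\le(1+\eta)\rho_*\}$, if $[3,4]\le0$, and if $[i,j]=0$ whenever $\{i,j\}\ne\{3,4\}$, then $\nu$ is a Dirac mass.
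\end{enumerate}
\end{theorem}

\begin{remark}
(1) Case (I) includes the quantum Navier--Stokes equations, $(\alpha,\beta)=(1,-1)$, and requires no upper bound on the density. Case (II) includes constant viscosity and capillarity, and all the coefficients considered in \cite{HK}. No bound on the velocity is assumed in either case.

(2) Part (1) of Theorem \ref{thm:rigid} is the main new ingredient. Part (2) is a variant of the theorem of \cite{D85} in which the velocity is unrestricted.

(3) Theorem \ref{thm:main} has two limitations. First, we do not prove a uniform lower bound on the density, and we claim nothing outside $\Omega$. The reason is that the viscous production in the velocity law is controlled by the dissipation only with the weight $\rho^{-(\gamma+1)/2}$; see \eqref{prod}. Second, as in \cite{CH,GL}, we do not prove that the limit is unique. In particular, for Riemann data we do not identify it with the self-similar solution.
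\end{remark}

Section \ref{sec:prelim} derives the four balance laws and states a div-curl lemma. In Section \ref{sec:apriori} we state the a priori estimates and deduce Theorem \ref{thm:main}. Theorem \ref{thm:rigid} is proved in Section \ref{sec:rigid}, the estimates in Sections \ref{sec:energy} and \ref{sec:local}, and Theorem \ref{thm:sharp} in Section \ref{sec:shock}. Appendix \ref{app} contains the proof of the div-curl lemma.

\section{Preliminaries}\label{sec:prelim}

\subsection{Four balance laws}
For a smooth solution of \eqref{NSK}, set
\[
k=\frac\delta2\kappa\rho_x^2,\qquad \Lambda=\delta\Big(\kappa\rho_{xx}+\frac12\kappa'\rho_x^2\Big),\qquad \tau=\e\mu u_x,\qquad J=\delta\rho\kappa\rho_xu_x,
\]
and
\begin{equation}\label{Sigma}
\Sigma=-\rho\Lambda+k-\tau=-\delta(\rho\kappa\rho_x)_x+\Big(3+\frac{\rho\kappa'}{\kappa}\Big)k-\tau .
\end{equation}
Direct computation gives
\[
k_x=\Lambda\rho_x,\qquad k_t+(2ku+J)_x=\Lambda m_x,
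\]
\[
u_t+b_x=\frac{\tau_x}{\rho}+\Lambda_x,\qquad E_t+(mb)_x=u\tau_x+m\Lambda_x .
\]
Define $V_j=F_j(\rho,u)+R_j$, where
\begin{equation}\label{R}
R_1=0,\qquad R_2=(0,\Sigma),\qquad R_3=\Big(0,\frac{\Sigma-k}\rho\Big),\qquad R_4=\big(k,\,u(\Sigma+k)+J\big).
\end{equation}
With $\dv(a_1,a_2)=\partial_ta_1+\partial_xa_2$, the identities above and \eqref{NSK} become
\begin{equation}\label{laws}
\dv V_1=\dv V_2=0,\qquad \dv V_3=\frac{\tau\rho_x}{\rho^2},\qquad \dv V_4=-\tau u_x .
\end{equation}
The capillarity does not appear in the source terms.

\subsection{A div-curl lemma}
We use the interaction identity of Varadhan; see \cite{GP}. Let $X=(a_1,a_2)$ and $Y=(c_1,c_2)$ be smooth and compactly supported in $\R^2$. Then
\begin{equation}\label{interaction}
\iint X\wedge Y=-\iint\big(\Phi\dv Y+\Psi\dv X\big),\qquad \Phi=\int_{-\infty}^xa_1,\quad \Psi=\int_x^\infty c_1 .
\end{equation}
Indeed, $\frac d{dt}\int\Phi c_1\,dx=\int(X\wedge Y+\Phi\dv Y+\Psi\dv X)\,dx$.

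Our fields are not bounded in dual Lebesgue spaces, so the classical div-curl lemma does not apply. The following substitute is in the spirit of M\"uller's theorem on the distributional determinant \cite{M}.

\begin{lemma}\label{lem:divcurl}
Let $q>1$, and let $X^n=(a_1^n,a_2^n)$, $Y^n=(c_1^n,c_2^n)$ and $Z^n=(e_1^n,e_2^n)$ be smooth fields on an open subset of $\R^2$. Assume that they are bounded in $L^q_\loc$, that their divergences are bounded in $L^1_\loc$, and that locally
\[
e_1^n\ge0,\qquad |a_1^n|^q+|c_1^n|\le C(1+e_1^n).
\]
Suppose that $X^n\rightharpoonup X$ and $Y^n\rightharpoonup Y$, and that $X^n\wedge Y^n$ converges in distributions to a Radon measure $\omega$. Then the absolutely continuous part of $\omega$ has density $X\wedge Y$.
\end{lemma}

The proof is given in Appendix \ref{app}.

\section{A priori estimates and Proof of Theorem \ref{thm:main}}\label{sec:apriori}

\subsection{A priori estimates}
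Both propositions below hold under the hypotheses of Theorem \ref{thm:main}. We omit the index $n$ where possible. The dissipation density is
\[
D=\e\mu u_x^2+\e\mu\rho^{\gamma-3}\rho_x^2+\e\delta\frac{\mu\kappa}\rho\Big(\rho_{xx}^2+\frac{\rho_x^4}{\rho^2}\Big).
\]

\begin{proposition}\label{prop:energy}
For every $L>0$,
\[
\sup_{0\le t\le T}\int_{-L}^L(E+k+\delta\rho^2\kappa)\,dx\le C_L,\qquad \int_0^T\!\!\int_\R D\,dx\,dt\le C,\qquad \e\|\mu(\rho)\|_{L^\infty}\to0 .
\]
\end{proposition}

\begin{proposition}\label{prop:local}
The following hold in $\Omega$.
\begin{enumerate}
\item The functions $\dv V_j$ and $W(\rho,u)$ are bounded in $L^1_\loc$. Moreover, $|F_j|\le CW^{7/8}$ locally, and $R_j\to0$ in $L^{8/7}_\loc$.
\item We have $V_i\wedge V_j-F_i\wedge F_j\to0$ in $L^1_\loc$ for $i=3$ and every $j$. In case \textup{(II)} this holds for all $i,j$.
\item We have $V_1\wedge V_2=\rho p+N+N'$, where $N\ge0$ is bounded in $L^1_\loc$ and $N'\to0$ in distributions.
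\end{enumerate}
\end{proposition}

\subsection{Commutation relations}
Since $W$ is bounded in $L^1_\loc(\Omega)$, a subsequence of $(\rho_n,u_n)$ generates a Young measure $\nu_{t,x}$ on $\Omega$; see \cite{B}. For almost every $(t,x)$, it is a probability measure supported away from $\rho=0$, with $\av W<\infty$. We use two standard facts about a continuous function $f$. If $|f|\le CW^{7/8}$, then $f(\rho_n,u_n)\rightharpoonup\av f$. If $f$ is bounded below, then any weak-$*$ limit of $f(\rho_n,u_n)$ in measures dominates $\av f\,dx\,dt$.

In particular, $V_j\rightharpoonup\av{F_j}$ in $L^{8/7}_\loc$. From \eqref{fields} we compute
\begin{equation}\label{wedges}
\begin{aligned}
F_1\wedge F_2&=\rho p,& F_3\wedge F_1&=\tfrac12\rho u^2-\rho h,\\
F_1\wedge F_4&=mp,& F_3\wedge F_2&=\tfrac12\rho u^3-Pu,\\
F_2\wedge F_4&=p(\tfrac12\rho u^2-P),\qquad & F_3\wedge F_4&=\tfrac14\rho u^4+\tfrac12pu^2-Ph .
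\end{aligned}
\end{equation}
After a further extraction, all the products in Proposition \ref{prop:local}(2),(3) converge in distributions to Radon measures. We apply Lemma \ref{lem:divcurl} to them with
\[
X^n=V_i\quad(i\le3),\qquad Y^n=V_j,\qquad Z^n=V_4,\qquad q=\min\{\gamma,8/7\}.
\]
Its pointwise hypothesis holds because $\rho^q+|u|^q+|m|\le C(1+E)$ locally in $\Omega$. The choice $i=2$ is needed only in case (II), where $|m|\le C|u|$.

\medskip\noindent$\bullet$ (Case (I)): The functions $F_3\wedge F_1$ and $F_3\wedge F_2$ are $O(W^{7/8})$. Hence $[3,1]=[3,2]=0$ almost everywhere. Next, consider
\[
f_\lambda=F_3\wedge F_4+\lambda F_1\wedge F_2=\frac{\rho u^4}4+\frac{pu^2}2-\frac{\rho^{2\gamma-1}}{\gamma\theta^2}+\lambda\frac{\rho^{\gamma+1}}\gamma .
\]
It is bounded below for every $\lambda>0$ if $\gamma<2$, and for $\lambda=1$ if $\gamma=2$. For such $\lambda$, since $N\ge0$, the limit of $V_3\wedge V_4+\lambda V_1\wedge V_2$ dominates $\av{f_\lambda}\,dx\,dt$. Taking absolutely continuous parts, we get
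\[
[3,4]+\lambda[1,2]\le0\quad\text{almost everywhere}.
\]
If $\gamma<2$, we use rational $\lambda$ and continuity to obtain this for all $\lambda>0$ outside a single null set. In either case we may take $\lambda=\av\rho^{\gamma-2}$, which gives \eqref{relations}.

\medskip\noindent$\bullet$ (Case (II)): The density is bounded. So $F_3\wedge F_4$ is bounded below, and the other five functions in \eqref{wedges} are $O(W^{7/8})$. Hence $[3,4]\le0$, and the other five commutators vanish.

\subsection{Strong convergence}
By Theorem \ref{thm:rigid}, $\nu_{t,x}$ is a Dirac mass almost everywhere. Thus $(\rho_n,u_n)$ converges locally in measure in $\Omega$, and almost everywhere along a subsequence. The bound on $W$ gives convergence in $L^2_\loc$. Together with Proposition \ref{prop:local}(1), it also gives
\[
k\to0,\qquad V_j\to F_j(\rho,u)\qquad\text{in }L^1_\loc(\Omega).
\]
Passing to the limit in \eqref{laws}, we obtain \eqref{Euler}, \eqref{EI} and the assertion on $u_t+b_x$.

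Finally, by \eqref{Sigma} and Proposition \ref{prop:energy}, the time derivative of $\int(\rho_n,m_n)\varphi\,dx$ is bounded in $L^2(0,T)$ for every $\varphi\in C_c^\infty(\R)$. Hence, along a subsequence, these integrals converge uniformly on $[0,T]$. This gives the statement on the initial datum, and completes the proof of Theorem \ref{thm:main}.\qed

\subsection{Notations}
The constants $c,C>0$ do not depend on $n$. They may depend on $T$, the constitutive laws, the far-field states and the bounds in the hypotheses. In Section \ref{sec:local} they may also depend on a compact subset of $\Omega$.

\section{Reduction of the Young measure}\label{sec:rigid}

In this section we prove Theorem \ref{thm:rigid}.

\subsection{Normalization}
For $\bar u\in\R$, the map $S(a_1,a_2)=(a_1,a_2-\bar ua_1)$ preserves $\wedge$. Replacing $u$ by $u-\bar u$ turns $F_1,\dots,F_4$ into
\[
SF_1,\qquad S(F_2-\bar uF_1),\qquad SF_3+\text{const},\qquad S\big(F_4-\bar uF_2+\tfrac12\bar u^2F_1\big).
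\]
Commutators are bilinear and antisymmetric, and they do not see additive constants. So the hypotheses of both parts of the theorem are invariant under this change.

The scaling $(\rho,u)\mapsto(\lambda\rho,\lambda^{\theta/2}u)$ multiplies each commutator by a power of $\lambda$. This power is $\lambda^{2\gamma-1}$ for $[3,4]$ and $\lambda^{\gamma+1}$ for $[1,2]$, so the hypotheses are again invariant. We may therefore assume that
\[
\av\rho=1,\qquad \av u=0 .
\]

\subsection{The main identity}
Put
\[
r=\rho-1,\quad \tp=p-p(1),\quad \tH=h-h(1),\quad \tP=P(\rho|1)=\rho\tH-\tp,\quad \tb=\frac{u^2}2+\tH,
\]
and write $A=\av{\rho u^2}$ and $\Pi=\av\tP$. Since $[3,1]=0$, we may compute $[3,4]$ with $F_3$ replaced by $(u,\tb)$ and $F_4$ replaced by
\[
F_4-h(1)F_1+\text{const}=\big(\tfrac12\rho u^2+\tP,\;m\tb\big).
\]
The product of these two fields is
\[
\tb\big(\tfrac12\rho u^2-\tP\big)=\tfrac14\rho u^4+\tfrac12\tp u^2-\tP\tH .
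\]
Therefore
\begin{align*}
[3,4]&=\av{\tfrac14\rho u^4+\tfrac12\tp u^2-\tP\tH}+\av\tb\big(\tfrac12A+\Pi\big),\\
[1,2]&=\av{r\tp}-A+\av m^2,
\end{align*}
and
\begin{equation}\label{c31}
0=[3,1]=\tfrac12A-\av{\rho\tH}+\av\tb=\tfrac12\big(A+\av{u^2}\big)-\av{r\tH}.
\end{equation}
The first form of \eqref{c31} gives
\begin{equation}\label{meanb}
\av\tb=\Pi+\av\tp-\tfrac12A .
\end{equation}
We add the three commutators, using the second form of \eqref{c31} and $A-\av{u^2}=\av{ru^2}$. The result is
\begin{equation}\label{key}
[3,4]+[1,2]=\frac14\av{\rho u^4}+\frac12\av{(\tp-r)u^2}+\av G+\av m^2+\av\tb\Big(\frac A2+\Pi\Big),
\end{equation}
where
\[
G(\rho)=r(\tp-\tH)-\tP\tH .
\]
As $r\to0$,
\[
\tH=r+\tfrac{\theta-1}2r^2+O(r^3),\quad \tP=\tfrac12r^2+\tfrac{\theta-1}6r^3+O(r^4),\quad \tp-\tH=\tfrac12r^2+\tfrac{\theta-1}3r^3+O(r^4),
\]
and so
\begin{equation}\label{Gexp}
G=\frac{1-\theta}{12}r^4+O(r^5).
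\end{equation}

\begin{lemma}\label{lem:G}
If $1<\gamma\le2$, then $G\ge0$ on $(0,\infty)$.
\end{lemma}

\begin{proof}
If $\gamma=2$, then $\tH=r$ and $\tP=\tp-\tH=r^2/2$, so $G=0$. Let $0<\theta<1$. Expand $G$ in powers of $\rho$. The constant term is $\frac1\gamma-\frac1\theta+\frac1{\gamma\theta}=0$. Hence $G$ is a linear combination of the five powers with exponents
\[
\theta<1<\theta+1<2\theta+1<\theta+2,
\]
and the last coefficient is $1/\gamma$. By Descartes' rule of signs for real exponents, $G$ has at most four positive zeros, counted with multiplicity. By \eqref{Gexp}, $\rho=1$ is a zero of order four near which $G\ge0$. So there is no other zero, and $G\ge0$ everywhere.
\end{proof}

\subsection{Proof of Theorem \ref{thm:rigid}}
\noindent$\bullet$ (Part (1)): Since $p$ is convex and $p'(1)=1$, we have $\tp\ge r$, and hence $\av\tp\ge0$. By \eqref{meanb}, the last term of \eqref{key} is at least
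\[
(\Pi-\tfrac12A)(\Pi+\tfrac12A)=\Pi^2-\tfrac14A^2 .
\]
The Cauchy--Schwarz inequality gives $A^2\le\av\rho\av{\rho u^4}=\av{\rho u^4}$. Therefore \eqref{relations}, \eqref{key} and Lemma \ref{lem:G} imply
\[
0\ge[3,4]+[1,2]\ge\Pi^2 .
\]
Thus $\rho=1$ holds $\nu$-almost everywhere. Then \eqref{c31} gives $\av{u^2}=0$, and $\nu$ is a Dirac mass.

\medskip\noindent$\bullet$ (Part (2)): Now $|r|\le\eta$ on the support of $\nu$. Put $s=\av{r^2}$ and $M=\av{u^4+r^4}$, so that $s^2\le M$. By \eqref{c31}, \eqref{meanb} and Taylor expansion,
\[
A=s,\qquad \Pi=\tfrac12s,\qquad \av\tp=\tfrac\theta2s,\qquad \av\tb=\tfrac\theta2s,
\]
each up to an error $O(\eta s)$. Moreover,
\[
\av m=\av{ru}=O(\eta M^{1/4}),\qquad \av{m\tb}=\av m+O(M^{3/4}).
\]
Since $[1,2]=0$, identity \eqref{key} becomes
\begin{equation}\label{small1}
[3,4]=\Big\langle\frac{u^4}4+\frac\theta4u^2r^2+\frac{1-\theta}{12}r^4\Big\rangle+\av m^2+\frac\theta2s^2+O(\eta M).
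\end{equation}
For the same reason, $[2,4]$ may be computed from $(m,\rho u^2+\tp)$ and the modified $F_4$, whose product is $\tp(\frac12\rho u^2-\tP)$. As $[2,4]=0$,
\begin{equation}\label{small2}
\begin{aligned}
{}[3,4]=[3,4]-[2,4]&=\av{(\tb-\tp)(\tfrac12\rho u^2-\tP)}+\av m\av{m\tb}+\big(\av\tb-\av\tp-A\big)\big(\tfrac12A+\Pi\big)\\
&=\tfrac14\av{(u^2-r^2)^2}+\av m^2-s^2+O(\eta M).
\end{aligned}
\end{equation}
Adding $\theta/2$ times \eqref{small2} to \eqref{small1} gives
\[
0\ge\Big(1+\frac\theta2\Big)[3,4]\ge\frac{2+\theta}{24}\av{3u^4+r^4}-C\eta M,
\]
where $C$ depends only on $\gamma$. For small $\eta$ this forces $M=0$.\qed

\section{Estimates on the energy and the dissipation}\label{sec:energy}

We prove Proposition \ref{prop:energy}. The first two steps adapt estimates of \cite{BDL,CP,GL}.

\subsection{The energy}
Let $R\ge1$ be a constant to be chosen. In this section $\hat\rho$ and $\hat u$ stand for $\hat\rho(x/R)$ and $\hat u(x/R)$. Put
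\[
\cE=\int_\R\Big(\frac12\rho(u-\hat u)^2+P(\rho|\hat\rho)+k\Big)dx,\qquad y=1+\frac\cE R .
\]
By \eqref{data}, $y(0)\le C_0$, with $C_0$ independent of $n$ and $R$. The integrand of $\cE$ equals
\[
E+k-\hat um+\big(\tfrac12\hat u^2-h(\hat\rho)\big)\rho+p(\hat\rho).
\]
Hence \eqref{laws} gives
\begin{equation}\label{energy}
\cE'+\int\tau u_x=-\int\hat u_x(\rho u^2+p+\Sigma)+\int\big(\tfrac12\hat u^2-h(\hat\rho)\big)_xm+u_+p(\rho_+)-u_-p(\rho_-).
\end{equation}
We claim that, with $C$ independent of $R$,
\begin{equation}\label{loc}
\int_{-R}^R(\rho u^2+p+|m|+k+\mu)\le C(R+\cE),\qquad \delta\int_{-R}^R\rho^2\kappa\le C(R+\cE)^3 .
\end{equation}
Both bounds follow from $\rho^\gamma\le C(1+P(\rho|\hat\rho))$, except for the second one in case (I) with $\beta<-2$. In that case let $\rho_0=\frac12\min\rho_\pm$ and $f=(\rho^{1+\beta/2}-\rho_0^{1+\beta/2})_+$. The set $\{f>0\}=\{\rho<\rho_0\}$ has measure at most $C\cE$, and $\delta\int f_x^2\le C\cE$. Poincar\'e's inequality gives $\delta\int f^2\le C\cE^3$, which proves the claim.

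Insert \eqref{Sigma} into \eqref{energy}. The two terms that are not covered directly by \eqref{loc} satisfy
\[
\Big|\int\hat u_x\tau\Big|\le\frac12\int\tau u_x+\frac C{R^2}\int_{-R}^R\mu,\qquad
\Big|\int\hat u_{xx}\,\delta\rho\kappa\rho_x\Big|\le\frac C{R^2}(R+\cE)^{3/2}\cE^{1/2}.
\]
Consequently
\[
Ry'+\frac12\int\tau u_x\le Cy^2 .
\]
For every $R\ge1+2CC_0T$, it follows that $y\le2C_0$ on $[0,T]$. With \eqref{loc}, this proves the first bound of the proposition, as well as
\begin{equation}\label{ux}
\e\iint\mu u_x^2\le C .
\end{equation}
We now fix $R$. For the remaining part of $D$ we use the following consequence of the mass equation. If $\Theta=\Theta(\rho)$ and $g=\Theta'$, then
\begin{equation}\label{Theta}
(\Theta_x)_t+(u\Theta_x+\rho gu_x)_x=0 .
\end{equation}

\subsection{Dissipation of the density in case (I)}
Let $w=u+\e\mu\rho_x/\rho^2$ be the Bresch--Desjardins velocity. By \eqref{Theta} with $g=\mu/\rho$,
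\[
(\rho w)_t+(\rho uw+p)_x=\rho\Lambda_x .
\]
Let $\tilde\cE$ be $\cE$ with $u$ replaced by $w$. The computation that gave \eqref{energy} now gives
\[
\tilde\cE'+\e\int\mu\rho^{\gamma-3}\rho_x^2+\e\int\Big(\frac{\mu\rho_x}\rho\Big)_x\Lambda\le C(1+\tilde\cE).
\]
Indeed, the only change on the right-hand side of \eqref{energy} is that $\rho u^2+\Sigma$ becomes $\rho uw+\Sigma+\tau$.

Put $B=\rho_x^2/\rho$ and $B^\perp=\rho_{xx}+\frac13(\alpha+\beta-2)B$. Integration by parts shows that $\int\rho^{\alpha+\beta-1}BB^\perp=0$. Hence
\begin{align*}
\int\Big(\frac{\mu\rho_x}\rho\Big)_x\Lambda&=\delta\int\rho^{\alpha+\beta-1}\Big(B^\perp+\frac{2\alpha-1-\beta}3B\Big)\Big(B^\perp+\frac{\beta-2\alpha+4}6B\Big)\\
&=\delta\int\rho^{\alpha+\beta-1}\Big(|B^\perp|^2+\frac{(2\alpha-1-\beta)(\beta-2\alpha+4)}{18}B^2\Big).
\end{align*}
The last coefficient is positive by (I); this is the strong coercivity condition of \cite{GL}. By \eqref{data}, \eqref{ux} and Gronwall's inequality, $\tilde\cE\le C$ and $\iint D\le C$.

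The bounds on $\cE$ and $\tilde\cE$ give $\e^2\int\rho^{2\alpha-3}\rho_x^2\le C$. Also, the integral of $\rho^\gamma$ over $\{\rho>2\max\rho_\pm\}$ is bounded. We apply the Cauchy--Schwarz inequality to $\partial_x\rho^{\alpha+\theta/2}$ on this set, and obtain $\e\sup\rho^{\alpha+\theta/2}\le C$. Since $\theta>0$, it follows that $\e\sup\rho^\alpha\to0$.

\subsection{Dissipation of the density in case (II)}
Here $\e\sup\mu\to0$ is clear. Take $g=\sqrt\kappa$ in \eqref{Theta}, so that $\Lambda=\delta g\Theta_{xx}$. Then
\[
(u\Theta_x)_t+(u^2\Theta_x+\rho guu_x)_x=\rho gu_x^2+\Theta_x\Big(-h_x+\frac{\tau_x}\rho+\Lambda_x\Big).
\]
Multiply by $\e$ and integrate:
\[
\e\iint\big(gh'\rho_x^2+\delta g\Theta_{xx}^2\big)=-\e\Big[\int u\Theta_x\,dx\Big]_0^T+\e\iint\rho gu_x^2-\e\iint\tau\Big(\frac{\Theta_x}\rho\Big)_x .
\]
The improper integral $\int\hat u\Theta_x\,dx$ is bounded, by integration by parts. Also, $\e|\int(u-\hat u)\Theta_x\,dx|\le C\e/\sqrt\delta\le C$. By \eqref{ux}, the first two terms on the right are therefore bounded.

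Since $\Theta$ is bounded, the identity $\int\Theta_x^4=-3\int\Theta\Theta_x^2\Theta_{xx}$ gives
\begin{equation}\label{GN}
\int\Theta_x^4\le C\int\Theta_{xx}^2 .
\end{equation}
So the third term is at most
\[
C\frac\e{\sqrt\delta}\Big(\e\iint u_x^2\Big)^{1/2}\Big(\e\delta\iint\Theta_{xx}^2\Big)^{1/2}\le C\Big(\e\delta\iint\Theta_{xx}^2\Big)^{1/2},
\]
and it can be absorbed. Using \eqref{GN} once more, we obtain $\iint D\le C$.\qed

\section{Estimates away from vacuum}\label{sec:local}

We prove Proposition \ref{prop:local}.

\subsection{Pointwise bounds}
On a compact subset of $\Omega$ we have, in both cases,
\[
\rho\ge c,\qquad \rho^2\kappa\le C\mu,\qquad \rho|\kappa'|\le C\kappa .
\]
The source terms in \eqref{laws} satisfy
\begin{equation}\label{prod}
0\le\tau u_x\le D,\qquad \frac{|\tau\rho_x|}{\rho^2}\le\rho^{-(\gamma+1)/2}D\le CD .
\end{equation}
So $\dv V_j$ is bounded in $L^1_\loc$. Now put
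\[
d=\Big(\frac\delta\e+\e\|\mu(\rho)\|_{L^\infty}\Big)D .
\]
By Proposition \ref{prop:energy} and \eqref{regime}, $d\to0$ in $L^1$. This is where the threshold $\delta=o(\e)$ enters. From the definitions,
\[
\tau^2\le d,\qquad \rho^2\Lambda^2+k^2\le C\frac\delta\e\frac{\rho^3\kappa}\mu D\le C\rho d,\qquad J^2=2k\,\delta\rho^2\kappa u_x^2\le Ckd .
\]
Hence
\begin{equation}\label{errors}
|\Sigma|+k\le C(\rho d)^{1/2},\qquad |J|\le C\rho^{1/4}d^{3/4}.
\end{equation}
Since $\rho\ge c$, and either $\gamma\le2$ or $\rho$ is bounded, we also have
\[
1+\rho^2+\rho b^2\le CW,\qquad E\le\rho b,\qquad \rho|u|^3+\rho^\gamma(1+|u|)\le CW^{7/8}.
\]
With \eqref{R} and \eqref{errors}, these give
\begin{equation}\label{growth}
|F_j|\le CW^{7/8},\qquad |R_j|\le C\big(W^{3/8}d^{1/2}+W^{1/8}d^{3/4}\big).
\end{equation}
Next,
\[
V_3\wedge V_4-F_3\wedge F_4=u^2(\Sigma+k)+uJ-bk-\frac{\Sigma-k}\rho(E+k).
\]
The right-hand side is at most $C\big(b(\rho d)^{1/2}+\rho^{1/4}|u|d^{3/4}+d\big)$ in absolute value. The corresponding differences for $V_3\wedge V_1$ and $V_3\wedge V_2$ are at most $C(1+|u|)(\rho d)^{1/2}$. Thus
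\begin{equation}\label{wedgeerr}
|V_i\wedge V_j-F_i\wedge F_j|\le C\big(W^{1/2}d^{1/2}+d\big)
\end{equation}
for $i=3$. In case (II) the same bound holds for $i=1,2$, and hence for all pairs. Indeed, the first components of $V_1$ and $V_2$ are then $O(1+|u|)$, and the second components of $F_1$ and $F_2$ are $O(b)$.

Finally, $V_1\wedge V_2=\rho p+\rho\Sigma$. In case (II) we take $N=0$ and $N'=\rho\Sigma$, which tends to zero in $L^2$. In case (I), formula \eqref{Sigma} gives $\rho\Sigma=N+N'$ with
\begin{equation}\label{NN}
N=(5+\beta)\rho k\ge0,\qquad N'=-\delta\,\Gamma(\rho)_{xx}-\rho\tau,\qquad \Gamma(\rho)=\int_1^\rho s^{\beta+2}\,ds .
\end{equation}
Here $\delta|\Gamma(\rho)|\le C(\delta/\e)\,\e\mu\,\rho$, which tends to zero in $L^1_\loc(\Omega)$.

\subsection{Higher integrability}
Let $\zeta,\varphi\in C_c^\infty(\Omega)$, with $0\le\zeta\le1$ and $\varphi=1$ on the support of $\zeta$. Put $\psi=\zeta^8$, so that $|\nabla\psi|\le C\psi^{7/8}$.

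We apply \eqref{interaction} to $X=\varphi V_i$, with $i\in\{1,3\}$, and $Y=\psi V_j$. The potentials $\Phi$ and $\Psi$ are bounded, by Proposition \ref{prop:energy}. The fields $V_1,V_2,V_3$ are bounded in $L^1_\loc$, by the same proposition and \eqref{errors}. In particular, $\dv X$ is bounded in $L^1$. Hence
\begin{equation}\label{hi}
\Big|\iint\psi\,V_i\wedge V_j\Big|\le C+C\iint\psi^{7/8}|V_j| .
\end{equation}

\noindent$\bullet$ (The density): Only case (I) needs an argument. For $(i,j)=(1,2)$, \eqref{NN} and \eqref{hi} give
\[
\iint\psi(\rho p+N)\le C+\iint\psi\rho|\tau|\le C+\iint\psi\rho^2 .
\]
Since $\gamma+1>2$, both $\rho^{\gamma+1}$ and $N$ are bounded in $L^1_\loc$. It follows that $\rho\tau\to0$ in $L^1_\loc$, and assertion (3) is proved.

\medskip\noindent$\bullet$ (The velocity): By \eqref{wedges}, $F_3\wedge F_4\ge\frac14W-C\rho^{\gamma+1}$. For $(i,j)=(3,4)$, the bounds \eqref{growth}, \eqref{wedgeerr} and \eqref{hi} therefore give
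\[
\iint\psi W\le C+C\iint\big(\psi(W+d)\big)^{7/8}+C\iint\psi\big(W^{1/2}d^{1/2}+d\big).
\]
By Young's inequality, $W$ is bounded in $L^1_\loc$. Assertions (1) and (2) now follow from \eqref{growth}, \eqref{wedgeerr} and H\"older's inequality, because $d\to0$ in $L^1$.\qed

\section{Viscous-dispersive shock waves and Proof of Theorem \ref{thm:sharp}}\label{sec:shock}

\subsection{The profile}
After a Galilean transformation and a reflection, the shock is stationary with mass flux $j>0$. Write $v=1/\rho$, so that $u=jv$ and $v_+<v_-$. Define $\Upsilon$ by
\[
\Upsilon'(v)=j^2(v-v_-)+p(1/v)-p(1/v_-),\qquad \Upsilon(v_-)=0 .
\]
The function $\Upsilon'$ is strictly convex, and it vanishes at $v_\pm$ by the Rankine--Hugoniot condition. Hence $\Upsilon$ has a nondegenerate local maximum $\Upsilon_+>0$ at $v_+$ and a nondegenerate local minimum at $v_-$. It reaches the value $\Upsilon_+$ again at some $v^*>v_-$.

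The profile equation is the second-order equation
\begin{equation}\label{profile}
\Upsilon'(v)=-\Sigma=\rho\Lambda-k+\tau .
\end{equation}
Since $(kv)_x=(k-\rho\Lambda)v_x$, the function $H=kv+\Upsilon(v)$ satisfies
\begin{equation}\label{H}
H_x=\e j\mu v_x^2 .
\end{equation}
Existence for all amplitudes is known \cite{FLP}. We recall the argument because it gives uniform bounds. The point $(v,v_x)=(v_+,0)$ is a saddle. Follow backward in $x$ the branch of its stable manifold on which $v>v_+$. Along it $H<\Upsilon_+$, so
\[
v_+<v<v^*,\qquad k\le C .
\]
By LaSalle's principle, the orbit tends to $(v_-,0)$ as $x\to-\infty$. Both equilibria are hyperbolic, so the convergence at both ends is exponential. We translate the profile so that $H(0)=\Upsilon_+/2$.

\subsection{The energy of the profile}
By \eqref{H}, $\e\int v_x^2\le C$. Hence $\int k\le C\delta/\e$ and $\int\tau^2\le C\e$. Multiply \eqref{profile} by $\Upsilon'(v)$, use \eqref{Sigma}, and integrate by parts. This gives
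\[
\int\Upsilon'(v)^2\le C\int(k+\tau^2)\le C\Big(\frac\delta\e+\e\Big).
\]
For $x<0$ we have $\Upsilon(v)\le\Upsilon_+/2$. So $v$ stays away from $v_+$, and $|v-v_-|\le C|\Upsilon'(v)|$. For $x>0$, either $kv\ge\Upsilon_+/4$ or $\Upsilon(v)\ge\Upsilon_+/4$. So $|v-v_+|^2\le C(k+\Upsilon'(v)^2)$. Consequently
\[
\int_{-\infty}^0|v-v_-|^2+\int_0^\infty|v-v_+|^2+\int_\R(k+\e^2v_x^2)\le C\Big(\frac\delta\e+\e\Big).
\]
This proves \eqref{data}, and the convergence when $\ell=0$.

\subsection{Failure of compactness}
Let $\ell>0$. By \eqref{H}, $0\le H_x\le C(\e/\delta)k\le C$. So there is a fixed interval $I$ around $0$ on which
\begin{equation}\label{window}
\tfrac14\Upsilon_+\le kv+\Upsilon(v)\le\tfrac34\Upsilon_+ .
\end{equation}
Moreover $|\rho_x|\le C\delta^{-1/2}$. Hence $\tau\to0$ uniformly, and $\delta\rho_{xx}$ is bounded by \eqref{profile}.

Suppose that a subsequence of $\rho_n$ converges almost everywhere to $\bar\rho$. For $0\le\varphi\in C_c^\infty(I)$ and any smooth $f$,
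\[
\delta\int\varphi\rho_x^2=-\delta\int(\rho-f)(\varphi\rho_x)_x+\delta\int\varphi\rho_xf_x\le C\|\bar\rho-f\|_{L^1(I)}+o(1),
\]
with $C$ independent of $f$. Hence $k\to0$ in $L^1_\loc(I)$, and $\Sigma\to0$ in distributions by \eqref{Sigma}. Then \eqref{profile} gives $\Upsilon'(1/\bar\rho)=0$, so $\Upsilon(1/\bar\rho)\in\{0,\Upsilon_+\}$ almost everywhere in $I$. This contradicts \eqref{window}.\qed

\appendix
\section{Proof of Lemma \ref{lem:divcurl}}\label{app}

\noindent$\bullet$ (Step 1: blow-up): Along a subsequence,
\[
|X^n|^q+|Y^n|^q+|Z^n|^q+|\dv X^n|+|\dv Y^n|+|\dv Z^n|
\]
converges weakly-$*$ to a Radon measure $\sigma$. Let $Q=(-1,1)^2$. By the differentiation theorem for measures, almost every point $z_0$ has the following two properties. First, $\sigma(z_0+r\overline Q)=O(r^2)$ as $r\to0$. Second, under the change of variables $z=z_0+rz'$, the objects $X$, $Y$ and $\omega$ converge in distributions on $Q$ to the constants $X(z_0)$, $Y(z_0)$ and $\omega_0$. Here $\omega_0$ is the density of the absolutely continuous part of $\omega$ at $z_0$.

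Fix such a point and a nonzero $\varphi\in C_c^\infty(Q)$. Take a sequence $r\to0$, and for each $r$ take $n$ large enough. We keep the notation $X^n,Y^n,Z^n$ for the resulting rescaled fields. They are bounded in $L^q(Q)$, and their divergences are $O(r)$ in $L^1(Q)$. Moreover,
\[
X^n\rightharpoonup X(z_0),\qquad Y^n\rightharpoonup Y(z_0),\qquad \iint\varphi^2X^n\wedge Y^n\to\omega_0\iint\varphi^2 .
\]
After subtracting the constant $X(z_0)$ from $X^n$, it suffices to show that $\iint\varphi^2X^n\wedge Y^n\to0$ when $X^n\rightharpoonup0$.

\medskip\noindent$\bullet$ (Step 2: the potentials): Let $0\le\chi\in C_c^\infty(Q)$ equal $1$ on the support of $\varphi$. Then
\[
\sup_t\int\chi e_1^n\,dx\le\|\dv(\chi Z^n)\|_{L^1}\le C .
\]
Hence $\varphi a_1^n$ is bounded in $L^\infty_tL^q_x$, and $\varphi c_1^n$ is bounded in $L^\infty_tL^1_x$. Let $\Phi^n$ and $\Psi^n$ be the potentials in \eqref{interaction} for the fields $\varphi X^n$ and $\varphi Y^n$, and let $q'=q/(q-1)$.

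The functions $\Phi^n$ are uniformly H\"older continuous in $x$, with exponent $1/q'$. They satisfy
\[
\Phi^n_t=-\varphi a_2^n+\int_{-\infty}^x\dv(\varphi X^n).
\]
Comparing $\Phi^n$ with its average over an $x$-interval of length $s\le1$, we get
\[
|\Phi^n(t,x)-\Phi^n(t',x)|\le Cs^{1/q'}+Cs^{-1}|t-t'|^{1/q'}+C\|\dv X^n\|_{L^1(Q)}.
\]
The last term tends to zero, and $\Phi^n\to0$ in distributions. Therefore $\Phi^n\to0$ uniformly on $Q$.

The functions $\Psi^n$ are bounded in $L^\infty$. Their derivatives
\[
\Psi^n_x=-\varphi c_1^n,\qquad \Psi^n_t=\varphi c_2^n+\int_x^\infty\dv(\varphi Y^n)
\]
are bounded in $L^1(Q)$. So $(\Psi^n)$ is precompact in $L^{q'}(Q)$.

\medskip\noindent$\bullet$ (Step 3: conclusion): By \eqref{interaction},
\[
\iint\varphi^2X^n\wedge Y^n=-\iint\Phi^n\dv(\varphi Y^n)-\iint\Psi^n\varphi\dv X^n-\iint\Psi^n\,X^n\cdot\nabla\varphi .
\]
The first term tends to zero because $\Phi^n\to0$ uniformly. The second does so because $\dv X^n\to0$ in $L^1$. The third does so because $X^n\rightharpoonup0$ in $L^q$ and $(\Psi^n)$ is precompact in $L^{q'}$.\qed

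\end{document}
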